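\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Main}{Main Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Aa}{\mathbb A^1}
\newcommand{\bA}{\mathsf A}\newcommand{\bT}{\mathsf T}\newcommand{\bH}{\mathsf H}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fC}{\mathfrak C}\newcommand{\fX}{\mathfrak X}
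\newcommand{\tw}{^{(1)}}
\DeclareMathOperator{\Attr}{Attr}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\len}{length}\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{Stable envelopes are Cohen--Macaulay sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Goals \& Results}

\subsection{From classes to sheaves}

\subsubsection{}
Stable envelopes are the K-theory classes from which Okounkov's lectures
\cite{O1} build $R$-matrices and quantum loop groups. They also give the basis
in which the shift operators of quasimap theory become the quantum
Knizhnik--Zamolodchikov operators.

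They are defined by an interpolation problem. A torus $\bA$ acts on a symplectic
variety $X$, and $F$ is a component of the fixed locus. One asks for a class on
$X\times F$ which looks like the attracting manifold near $F$, and whose
restriction to every other fixed component has a small Newton polytope.

\subsubsection{}
Such a restriction is an alternating sum of $\Tor$ sheaves. Is there a complex
for which the bound holds for each $\Tor$ separately? If $\dim\bA=1$, there is,
by \cite{HL}. The Yang--Baxter equation needs tori of higher rank, and for these
the question is left open in \cite[\S9.2]{O1}.

One may also ask what kind of complex this is. Even in rank one it is built by
taking cones, with no evident control of its cohomological degrees.

\subsubsection{}
We answer both questions.

\begin{Main}
Let $X$ be a conical symplectic resolution, for example any Nakajima variety.
Let $\bA$ be a torus that preserves the symplectic form and commutes with the
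conical action. Fix a component $F\subset X^\bA$, a chamber, and a generic slope.
Up to a sign and a line bundle on $F$, the K-theoretic stable envelope of $F$ is
the class of a canonical Cohen--Macaulay sheaf $K$ on $X\times F$. Moreover:
\begin{itemize}
\item[---] all sheaves $\Tor_i(K,\cO_{F'\times F})$ obey the Newton polytope bound,
\item[---] the triangle lemma holds as an isomorphism of kernels,
\item[---] $K$ is a flat limit of the structure sheaves of the attracting
manifolds in an affine deformation of $X$.
\end{itemize}
\end{Main}

This is the combination of Theorem~\ref{t_exist}, Corollary~\ref{c_sympl},
Proposition~\ref{p_triangle} and Theorem~\ref{t_CM}. The first of these needs no
symplectic form. It gives a necessary and sufficient condition for stable
envelopes to exist in the derived category of any smooth variety that is
projective over an affine one.

\subsection{The two arguments}

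\subsubsection{}
For existence, we take the complex given by one generic cocharacter and show that
it already satisfies the bound in all directions. The amount by which its Newton
polytope sticks out is a convex function of the direction. This function vanishes
near two opposite directions, and therefore vanishes identically.

\subsubsection{}
For the Cohen--Macaulay property, we put $X$ in its twistor family, reduce modulo
$p$, and quantize. The central fiber then splits into $p$ fibers, and each of them
carries a stable envelope again, with a new slope. A fixed proportion of the new
slopes can be made close to the old one. An unwanted cohomology sheaf would thus
reproduce itself more times than semicontinuity allows.

\subsection{What is old and what is new}

\subsubsection{}
The rank one theory is due to Halpern-Leistner \cite{HL}, see also \cite{BFK}. It
is recalled in Lemma~\ref{l_stratum}. Windows shaped like zonotopes come from
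\cite{SV,HLS}, and have been extended to a large class of stacks in \cite{BPT}.
In K-theory and elliptic cohomology, stable envelopes are constructed in
\cite{AO,O2}.

Categorical stable envelopes have been announced by Halpern-Leistner, Maulik and
Okounkov. Their manuscript is described as not yet available in \cite{COZZ}. I have
not seen it, and it may well overlap with Section~\ref{s_any}. For symmetric quiver
varieties, \cite{COZZ} notes that windows and Hall products compose to a functor
lifting the K-theoretic envelope. To my knowledge, the criterion of
Theorem~\ref{t_exist}, its proof, and Theorem~\ref{t_CM} are new.

\subsubsection{}
In cohomology, stable envelopes are obtained by specialization from an affine
deformation in \cite[\S3.7]{MO}. Theorem~\ref{t_CM} is the same statement for
sheaves. A precedent for it is the case of cotangent bundles of flag varieties.
There stable envelopes are motivic Chern classes \cite{AMSS}, and the associated
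graded of a Hodge module is Cohen--Macaulay \cite{Sa}.

The idea that stable envelopes correspond to standard modules in characteristic
$p$ belongs to Bezrukavnikov and Okounkov, see \cite{O3}. The quantization we use
is that of Bezrukavnikov and Kaledin \cite{BK2}, applied to the twistor family as
in \cite{Ka}. The splitting argument adapts those of \cite{BK1,BL,KT}. Using
Frobenius in place of Hodge theory goes back to \cite{DI}.

\subsubsection{}
This paper concerns only the stable envelope part of \cite{O1}. It does not lift
the curve counts themselves to derived categories, and it has no bearing on the
conjectures about membranes made there.

\section{Some preparation}

\subsection{Weights and attracting sets}

\subsubsection{}
Let $X$ be a smooth connected complex variety, projective over the affine variety
$X_0=\Spec\C[X]$. Let a torus $\bT$ act on $X$, and let $\bA\subset\bT$ be a
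subtorus with character lattice $\Lambda$. We write $D(X)$ for the bounded derived
category of $\bT$-equivariant coherent sheaves. All functors, including
restriction, are derived.

For $E\in D(X)$ and a component $F\subset X^\bA$, we define
\[
\deg E|_F=\text{convex hull of the $\bA$-weights of all }\Tor_i(E,\cO_F)
\ \subset\ \Lambda\otimes\R .
\]
If $\lambda$ is a cocharacter of $\bA$, then $E|_{X^\lambda}=\bigoplus_m E_m$ splits
by $\lambda$-weights. The support of $E_m$ is closed and $\bT$-invariant. It meets
$F$ if and only if $m=\lambda(\chi)$ for some weight $\chi$ of $E|_F$.

\subsubsection{}
Fix a chamber $\fC$ for the normal weights of $X^\bA$, and a cocharacter $\xi\in\fC$.
The normal bundle to $F$ splits as $N_{F,>0}\oplus N_{F,<0}$ by the sign of the
$\xi$-weight. We have the attracting manifold and its affine projection
\[
\Attr(F)=\{x\mid \lim_{z\to0}\xi(z)x\in F\},\qquad \pi:\Attr(F)\to F .
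\]
We call these manifolds \emph{strata}. Their union $\Attr(X)$ is closed, because it
is the preimage of the attracting set of $X_0$.

Let $\le$ be the transitive relation generated by the condition that $F'\le F$ when
$F'$ meets $\overline{\Attr(F)}$. It is a partial order, since the $\xi$-weight of an
ample line bundle strictly increases along it \cite[\S3.2]{MO}. The union of any
downward closed set of strata is closed. Hence such a union can be deleted one
stratum at a time, each stratum being closed in what is left.

\subsubsection{}
We embed $\Attr(F)$ in $X\times F$ as the graph of $\pi$. The full attracting set
$\Attr^f\subset X\times F$ is the smallest closed subset that contains the diagonal
and contains every point whose limit it contains. Writing $\bar x$ for the image of
$x$ in $X_0$, we have
\begin{equation}\label{e_S}
\Attr^f\subset S=\{(x,y)\in\Attr(X)\times F\mid \lim_{z\to0}\xi(z)\bar x=\bar y\}.
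\end{equation}
The set $S$ is closed, and proper over $X$.

\subsection{One stratum at a time}

\subsubsection{}
Let $U$ be a smooth quasiprojective $\bT$-variety, and let $F$ be a component of
$U^\xi$ such that $Z=\Attr(F)$ is closed. Write $i:Z\to U$ for the inclusion and
\[
\eta=\eta_F=\text{the $\xi$-weight of }\det N_{F,<0}^\vee\ \ge 0 .
\]
In the following lemma, weights are $\xi$-weights of the restriction to $F$.

\begin{Lemma}[\cite{HL}]\label{l_stratum}\leavevmode
\begin{itemize}
\item[(a)] If $b-a<\eta$ for every weight $a$ of $E$ and every weight $b$ of $E'$, then
$\RHom_U(E,E')=\RHom_{U\setminus Z}(E,E')$.
\item[(b)] For any $w\in\R$, every object of $D(U\setminus Z)$ has an extension to $U$
with weights in $[w,w+\eta)$.
\item[(c)] The weights of a nonzero object supported on $Z$ span an interval of length
at least $\eta$.
\item[(d)] The objects $i_*\pi^*\cG$, $\cG\in D(F)$, generate all objects supported on $Z$.
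\end{itemize}
\end{Lemma}

\subsubsection{}\label{s_loc}
Parts (b) and (d) are contained in Theorem~2.10 and Amplification~2.11 of \cite{HL}.
Part (c) is (a) with $E'=E$.

We recall the proof of (a), since it will be needed in a wider setting. For a perfect
complex $M$, the local cohomology $R\Gamma_Z(M)$ has a filtration with pieces
\begin{equation}\label{e_loc}
R\Gamma\big(F,\ M|_F\otimes S^jN_{F,>0}^\vee\otimes S^lN_{F,<0}\otimes\det N_{F,<0}\big)
[-\rk N_{F,<0}],
\end{equation}
finitely many of them in each weight. For $M=E^\vee\otimes E'$ all weights here are
negative, so there are no invariants. This works over any field, and after any flat
Noetherian base change of the ring of $\xi$-invariant functions.

\section{Tori of any rank}\label{s_any}

\subsection{The criterion}

\subsubsection{}
Choose a point $\sigma_F\in\Lambda\otimes\R$ for each fixed component, and put
\[
\Delta_F=\sigma_F+\sum_{w\in N_{F,<0}}[0,-w],
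\]
where weights are counted with multiplicity. Thus $\Delta_F-\sigma_F$ is the Newton
polytope of $\Lambda^\bullet N^\vee_{F,<0}$. We call $\sigma$ \emph{generic} if
$\sigma_{F'}-\sigma_F\notin\Lambda$ whenever $F'<F$.

\begin{Definition}\label{d_env}
An \emph{envelope} of $F$ is an object $K\in D(X\times F)$ with
\begin{itemize}
\item[(i)] an isomorphism $K\cong\cO_{\Attr(F)}$ away from $\bigcup_{F'<F}\Attr(F')\times F$,
\item[(ii)] $\deg K|_{F'\times F}\subset\Delta_{F'}-\sigma_F$ for all $F'$.
\end{itemize}
\end{Definition}

\begin{Theorem}\label{t_exist}
All fixed components have envelopes if and only if, for every cocharacter $\lambda$ of $\bA$,
\begin{equation}\tag{$\star$}\label{star}
F'\cap\overline{\Attr(F)^\lambda}\neq\varnothing\quad\Longrightarrow\quad
\lambda(\Delta_F)\subset\lambda(\Delta_{F'}).
\end{equation}
For generic $\sigma$, an envelope is supported on $\Attr^f$, and is unique up to a unique
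isomorphism compatible with \textup{(i)}.
\end{Theorem}

\subsubsection{}
The condition is vacuous if $\dim\bA=1$. In higher rank it can fail for every $\sigma$.
Blow up a fixed point of a toric surface at which the weight $u$ is repelling and the
weight $v$ is attracting. The two new fixed points $F>F'$ have repelling weights $u$ and
$u-v$. If $\lambda\ne0$ fixes the exceptional curve, then $\lambda(\Delta_F)$ is a segment
and $\lambda(\Delta_{F'})$ is a point.

\subsection{Uniqueness and convexity}

\subsubsection{}
We say that $E\in D(X\times F)$ is \emph{$\xi$-strict} if, for all $F'\ne F$, the
$\xi$-weights of $E|_{F'\times F}$ lie in the interior of $\xi(\Delta_{F'}-\sigma_F)$.

For generic $\sigma$, an envelope is $\xi$-strict for every $\xi\in\fC$. Indeed, only
$F'<F$ matter. For these, $\xi$ attains its extrema on $\Delta_{F'}-\sigma_F$ only at
vertices, and the vertices are not lattice points.

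\begin{Lemma}\label{l_unique}
Suppose $E$ is $\xi$-strict, is supported on $\Attr(X)\times F$, and is identified with
$\cO_{\Attr(F)}$ on an invariant neighborhood of $F\times F$. Then $E$ is supported on
$\Attr^f$ and satisfies \textup{(i)}. Two such objects are related by a unique isomorphism
compatible with the identifications.
\end{Lemma}

\begin{proof}
Suppose $\supp E\setminus\Attr^f$ meets $\Attr(F')\times F$, and take $F'$ maximal. Then
$F'\neq F$, because the given neighborhood contains $\Attr(F)\times F$. Delete $\Attr^f$
and all strata which are not $\ge F'$. On the remaining open set, $E$ is nonzero and
supported on the stratum of $F'$. This contradicts Lemma~\ref{l_stratum}(c).

So $\supp E\subset\Attr^f$, and (i) follows. For the last claim, apply
Lemma~\ref{l_stratum}(a) to the strata below $F$, one at a time.
\end{proof}

\subsubsection{}
The passage from one direction to all directions is the following

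\begin{Proposition}\label{p_convex}
Let $E\in D(X)$, let $P=\deg E|_F$, and let $\Delta$ be a translate of $\Delta_F$. Assume that
\begin{itemize}
\item[(1)] $\xi(P)$ lies in the interior of $\xi(\Delta)$, and
\item[(2)] for every cocharacter $\lambda$ and every $m>\max\lambda(\Delta)$, the summand $E_m$
of $E|_{X^\lambda}$ is supported on $\Attr(F)$ in some invariant neighborhood of $\Attr(F)$.
\end{itemize}
Then $P\subset\Delta$.
\end{Proposition}

\begin{proof}
We may assume $P\neq\varnothing$. For a real cocharacter $\nu$, put
\[
h_P(\nu)=\max\nu(P),\qquad h_\Delta(\nu)=\max\nu(\Delta),\qquad g=\max(h_P-h_\Delta,0).
\]
We must show that $g=0$. By (1), $g$ vanishes near $\xi$ and near $-\xi$. The convex hull of
these two neighborhoods is a neighborhood of $0$, and $g$ is nonnegative and positively
homogeneous. So it is enough to prove that $g$ is convex.

Both $h_P$ and $h_\Delta$ are linear on the cones of some rational fan. By continuity, it
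suffices to check convexity along a general line, near each of its points $\nu$. If
$g(\nu)=0$, then $\nu$ is a minimum of a piecewise linear function of one variable, which is
therefore convex near $\nu$. If $g(\nu)>0$, then $g=h_P-h_\Delta$ near $\nu$. This is linear
unless $\nu$ lies inside a cone $\tau$ of codimension one.

In that case, the faces $P^\nu$ and $\Delta^\nu$ on which $\nu$ is maximal are segments parallel
to $\tau^\perp$, possibly of length zero. The slopes of $h_P$ and $h_\Delta$ jump across $\tau$
by the lengths of these segments, up to a common positive factor. We thus need
\begin{equation}\label{e_edge}
\len P^\nu\ \ge\ \len\Delta^\nu .
\end{equation}
This is clear if $\Delta^\nu$ is a point. Otherwise $\tau^\perp$ is spanned by a weight of
$N_{F,<0}$, so lengths can be measured by $\xi$.

Move $\nu$ slightly inside $\tau$ and rescale it, to get a cocharacter $\lambda$ with the same
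faces and with $g(\lambda)>0$. Let $m=h_P(\lambda)$, so that $\deg E_m|_F=P^\lambda$. By (2),
$E_m$ is a nonzero complex on an open subset of $X^\lambda$, supported on the attracting
manifold of $F$ in $X^\lambda$. Lemma~\ref{l_stratum}(c) says that $\xi(P^\lambda)$ has length
at least
\[
\sum_{w\in N_{F,<0},\ \lambda(w)=0}|\xi(w)| .
\]
This is the length of $\xi(\Delta^\lambda)$, which proves \eqref{e_edge}.
\end{proof}

\subsection{Proof of Theorem \ref{t_exist}}

\subsubsection{}
The statements about support and uniqueness follow from Lemma~\ref{l_unique}.

Suppose $K$ is an envelope of $F$, and let $m$ be an endpoint of $\lambda(\Delta_F-\sigma_F)$.
The fiber of $K$ at a point of $\Attr(F)^\lambda$ is the exterior algebra of the conormal
space, so it contains the $\lambda$-weight $m$. Hence $\supp K_m$ contains the closure of
$\Attr(F)^\lambda$ in $X\times F$. By \eqref{e_S}, this closure maps onto the closure in $X$.
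If the latter meets $F'$, then (ii) gives $m\in\lambda(\Delta_{F'}-\sigma_F)$. So \eqref{star}
is necessary.

\subsubsection{}
Assume \eqref{star}. Let $L_F$ be the weight at $F$ of an ample equivariant line bundle, and
replace $\sigma_F$ by $\sigma_F+\varepsilon L_F$. This preserves \eqref{star}, because
$\lambda$-weights of a line bundle are locally constant on $X^\lambda$. For small
$\varepsilon>0$, we now have $\xi(\sigma_{F'}-\sigma_F)\notin\Z$ for all $F'<F$.

Start with $\cO_{\Attr(F)}$ and put back the strata below $F$, from the top down, using
Lemma~\ref{l_stratum}(b). We get a $\xi$-strict object $K$ satisfying (i), and the same $K$
serves for all small $\varepsilon>0$. Since (ii) is a closed condition on $\sigma$, it suffices
to prove it for the perturbed $\sigma$.

\subsubsection{}
We prove (ii) by descending induction on $F'\le F$, the case $F'=F$ being clear. We apply
Proposition~\ref{p_convex} to $F'\times F\subset X\times F$ and $\Delta=\Delta_{F'}-\sigma_F$.
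Only hypothesis (2) needs to be checked.

Let $m>\max\lambda(\Delta)$, and let $W$ be an irreducible component of $\supp K_m$ that meets
$\Attr(F')\times F$. Its generic point lies in $\Attr(F'')^\lambda\times F$ for some $F''$.
Being closed and invariant, $W$ meets both $F'\times F$ and $F''\times F$. In particular, $F'$
meets the closure of $\Attr(F'')^\lambda$. If $F''\ne F'$, then induction and \eqref{star} give
\[
m\le\max\lambda(\Delta_{F''}-\sigma_F)\le\max\lambda(\Delta_{F'}-\sigma_F),
\]
a contradiction. So $W$ lies in the closure of $\Attr(F')\times F$. Deleting the boundary of
this stratum, and the components of $\supp K_m$ that miss it, we get the neighborhood required
in (2). \qed

\subsection{Slopes and functors}

\subsubsection{}
Call the action \emph{self-dual} if the normal weights of each $F$ are symmetric under
$w\mapsto-w$. This is so if $\bA$ preserves a symplectic form. A \emph{slope} is an element
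$s\in\Pic(X)\otimes\R$. Its weights $s_F$ are defined up to a common translation, and we set
\[
\sigma_F=s_F+\tfrac12\sum_{w\in N_{F,<0}}w ,
\]
so that $\Delta_F$ is centered at $s_F$. We call $s$ generic if $\sigma$ is.

\begin{Corollary}\label{c_sympl}
For a self-dual action and a generic slope $s$, every fixed component has a unique envelope $K_s$.
\end{Corollary}

\begin{proof}
The interval $\lambda(\Delta_F)$ has center $\lambda(s_F)$ and length $\frac12\sum|\lambda(w)|$,
summed over all weights of $TX|_F$. Both depend only on the component of $X^\lambda$ that
contains $F$.
\end{proof}

The normalization of \cite[\S9.1]{O1} multiplies $\cO_{\Attr(F)}$ by
$\pm(\det N_{<0}/\det N^{1/2})^{1/2}$. With this factor, the class of $K_s$ satisfies the axioms
given there for polarization $T^{1/2}$ and slope $s+\frac12\det T^{1/2}$. It is therefore the
K-theoretic stable envelope.

\subsubsection{}
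Equivariant line bundles on $\Attr(F)$ are pulled back from $F$. So uniqueness gives
\begin{align}
K_{s+M}&\cong K_s\otimes(M\boxtimes M^{-1}|_F),\qquad M\in\Pic(X),\label{e_twist}\\
K_s^\vee[c]&\cong K_{-s}\otimes\det(N_{F,<0}\oplus TF),\label{e_dual}
\end{align}
where $c$ is the codimension of $\Attr(F)$ in $X\times F$.

\subsubsection{}
Let $\sigma$ be generic and satisfy \eqref{star}. By \eqref{e_S}, the envelope is the kernel of
a functor $\Stab_F:D(F)\to D(X)$. Let $D(F)_\chi$ consist of the complexes on which $\bA$ acts
by the character $\chi$.

\begin{Proposition}
The functor $\Stab_F$ is fully faithful on each $D(F)_\chi$. The images generate the category
of complexes supported on $\Attr(X)$, and
\[
\RHom\big(\Stab_FD(F)_\chi,\ \Stab_{F'}D(F')_{\chi'}\big)=0
\]
whenever $(F,\chi)\ne(F',\chi')$ and $\xi(\chi-\sigma_F)\ge\xi(\chi'-\sigma_{F'})$.
\end{Proposition}

\begin{proof}
For $\cG\in D(F)_\chi$, the $\xi$-weights of $\Stab_F\cG$ at $F''$ lie in
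$\xi(\Delta_{F''}+\chi-\sigma_F)$, and in its interior if $F''\ne F$. If $F\neq F'$, then
Lemma~\ref{l_stratum}(a) lets us delete all strata, and we get zero.

If $F=F'$, we can delete the strata below $F$. What remains is filtered by
\[
\RHom_F(\cG,\cG'\otimes\Lambda^lN_{F,<0}\otimes S^jN^\vee_{F,>0})[-l].
\]
For $\xi(\chi)\ge\xi(\chi')$, these vanish unless $j=l=0$ and $\chi=\chi'$. Generation follows
from Lemma~\ref{l_stratum}(d), by induction on the strata.
\end{proof}

\subsubsection{}
Let $\bA'\subset\bA$ be a subtorus, with a cocharacter $\xi'\in\overline\fC$ such that
$X^{\xi'}=X^{\bA'}$. Let $Y$ be the component of $X^{\bA'}$ that contains $F$. The triangle
lemma takes the following form.

\begin{Proposition}\label{p_triangle}
Suppose the action is self-dual, and $s$ is generic for both $\bA$ and $\bA'$. Put
$s'=s|_Y+\frac12\det N_{Y,<0}$. Then
\[
K_s^{Y\subset X}\circ K_{s'}^{F\subset Y}\cong K_s^{F\subset X}.
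\]
\end{Proposition}

\begin{proof}
The slope $s'$ is chosen so that $X$ and $Y$ give the same $\sigma_{F'}$ for $F'\subset Y$. We
check that the convolution $E$ satisfies the hypotheses of Lemma~\ref{l_unique} for the
cocharacter $l\xi'+\xi$, $l\gg0$.

Near $Y$, the functor $\Stab_Y$ is $i_*\pi^*$. Hence $E\cong\cO_{\Attr(F)}$ near $F\times F$. At
any other $F'\subset Y$, this functor adds the weights of $\Lambda^\bullet N_{Y,<0}^\vee$, so the
strict bound in $Y$ gives the strict bound in $X$. At $F'\not\subset Y$, the strict bound holds
for $\xi'$. There are finitely many weights, so it holds for $l\xi'+\xi$.

Finally, let $(x,y)\in\supp E$. By \eqref{e_S}, the point $\bar x\in X_0$ has a limit under
$\xi'$, which in turn has a limit under $\xi$. So $\bar x$, and hence $x$, has a limit under
$l\xi'+\xi$.
\end{proof}

\section{The Cohen--Macaulay property}

\subsection{The twistor family}

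\subsubsection{}
From now on, $X$ is a conical symplectic resolution of dimension $2n$. Thus $X\to X_0$ is
birational, and a group $\Gm$ acts on $X$, contracting $X_0$ to a point and giving the symplectic
form positive degree. We use the word \emph{degree} for this action, with functions in degrees
$\ge0$, and keep the word \emph{weight} for $\bA$. We take $\bT=\bA\times\Gm$.

The fiber $C\subset X$ over the vertex is called the core. It is projective and homotopy
equivalent to $X$. We recall, see \cite{BPW,MO}, that
\[
H^{>0}(X,\cO)=0,\qquad \rk\Pic(X)=b_2(X)=:b,
\]
and that all subvarieties of $X\times_{X_0}X$ are isotropic for the difference of the two
symplectic forms.

\subsubsection{}
An ample line bundle $L$ determines a smooth $\bT$-equivariant family
\[
t:\cX\to\Aa,\qquad t^{-1}(0)=X,
\]
called the twistor deformation. See \cite[\S2.1]{Ka} for its construction, and \cite{Na,BPW} and
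\cite[\S3.7]{MO} for its algebraic and equivariant form. It has the following properties.
\begin{itemize}
\item[---] The function $t$ has weight zero and positive degree. The map $\cX\to\Spec\C[\cX]$ is
projective, and is an isomorphism over $t\ne0$.
\item[---] We have $H^{>0}(\cX,\cO)=0$, and line bundles on $X$ extend to $\cX$.
\item[---] The principal bundle $\cZ\to\cX$ of $L$, whose group we call $\bH\cong\Gm$, has a
symplectic form of positive degree, invariant under $\bA\times\bH$.
\end{itemize}
Contracting this form with the Euler vector field, we write it as $d\alpha$, where $\alpha$ is
homogeneous and $\bA\times\bH$-invariant. Each $F\subset X^\bA$ is the central fiber of a unique
component $\cF\subset\cX^\bA$, which has the same normal weights.

\subsubsection{}
Fix $F$ and a generic slope $s$. Adding $\varepsilon L$ to $s$ does not change $K_s$. So we may
assume that
\begin{equation}\label{e_nonint}
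\xi(\sigma_{F'}-\sigma_F)\notin\Z\quad\text{for all }\cF'<\cF .
\end{equation}
Corollary~\ref{c_sympl} gives an envelope $\cK_s\in D(\cX\times\cF)$. Put $d=\frac12(\dim X+\dim F)$.

\begin{Theorem}\label{t_CM}
The complex $\cK_s$ is a Cohen--Macaulay sheaf of dimension $d+1$, flat over $\Aa$. Over $t\neq0$
it is $\cO_{\Attr(\cF)}$. Its fiber over $t=0$ is $K_s$, which is therefore a Cohen--Macaulay
sheaf of dimension $d$.
\end{Theorem}

In particular, $\cK_s$ is a torsion-free sheaf of rank one on the closure of $\Attr(\cF)$. Being
Cohen--Macaulay, it is determined as an extension of $\cO_{\Attr(\cF)}$ by its stalks at the
finitely many generic points of the central fiber. These sheaves increase with the slope.

\begin{Corollary}
If $s'-s$ is ample, then the identity of $\cO_{\Attr(\cF)}$ extends to an inclusion
$\cK_s\subset\cK_{s'}$.
\end{Corollary}

\begin{proof}
Passing from $s$ to $s'$ moves the intervals at all $\cF'<\cF$ to the left. So the map exists by
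Lemma~\ref{l_stratum}(a). It is injective because $\cK_s$ is torsion-free.
\end{proof}

\subsection{First reductions}

\subsubsection{}\label{s_supp}
By Lemma~\ref{l_unique}, the envelopes do not change if $\bA$ is replaced by $\xi$. So from now
on $\bA=\Gm$ and $\Lambda=\Z$. The bound at $\cF'$ is the interval
\begin{equation}\label{e_I}
I_{F'}(s)=s_{F'}-s_F+\tfrac12\eta_F+\big[-\tfrac12\eta_{F'},\tfrac12\eta_{F'}\big].
\end{equation}

The support of $\cK_s$ lies in the set \eqref{e_S} for $\cX$. Over $t\neq0$, this set is
$\Attr(\cF)$. Over $t=0$, it is a union of affine bundles of rank $n-\frac12\dim F'$ over the
isotropic subvarieties $F'\times_{X_0}F\subset F'\times F$. So its dimension there is at most $d$.
In particular,
\begin{equation}\label{e_dim}
\dim\supp\cH^m(\cK_s)\le d\quad\text{for }m\ne0 .
\end{equation}

\subsubsection{}
Everything now rests on the following

\begin{Proposition}\label{p_top}
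We have $\cH^m(\cK_s)=0$ for $m>0$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{t_CM}]
The support of $\cK_{-s}$ has codimension $c=d+1$. By Proposition~\ref{p_top} for $-s$, the
complex $\cK_{-s}^\vee[c]$ has no cohomology in negative cohomological degrees. By \eqref{e_dual},
neither does $\cK_s$. Hence $\cK_s$ is a sheaf, and by symmetry so is $\cK_s^\vee[c]$. This means
that $\cK_s$ is Cohen--Macaulay.

Its support meets $t=0$ in dimension at most $d$, so it is flat over $\Aa$. Its restriction to
$\cX\times F$ and the pushforward of $K_s$ to $\cX\times F$ agree away from the lower strata, and
both have weights in the interiors of the intervals \eqref{e_I}. They are isomorphic by
Lemma~\ref{l_stratum}(a).
\end{proof}

\subsection{Reduction modulo $p$}

\subsubsection{}
We need one more fact in characteristic zero.

\begin{Lemma}\label{l_Omega}
The groups $H^i(\cX,\Omega^1)$ vanish in negative degrees. In degree zero, $H^0$ vanishes and
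$H^1$ has dimension at most $b$.
\end{Lemma}

\begin{proof}
Apply \eqref{e_loc} to the conical action. Its strata cover $\cX$, and its fixed components are
projective. Let $Q_0$ be the fixed component of the open stratum, and $Q_1,\dots,Q_r$ those of the
strata of codimension one. There are no terms of negative degree, and the terms of degree zero are
\[
R\Gamma(Q_0,\Omega^1_{Q_0})\quad\text{and}\quad R\Gamma(Q_i,\cO)[-1],\quad i\geq1 .
\]
The same computation for $\cO_\cX$ gives $h^{0,1}(Q_0)=0$, so $h^{1,0}(Q_0)=0$. Finally,
$h^{1,1}(Q_0)+r\le b_2(\cX)=b$ by the Bia\l ynicki-Birula decomposition.
\end{proof}

\subsubsection{}\label{s_N}
Suppose Proposition~\ref{p_top} fails for a slope $s_0$. Write $\cK=\cK_{s_0}$, and let $m>0$ be
maximal with $\cH^m(\cK)\neq0$.

Choose $b$ independent line bundles on $X$, extend them equivariantly to $\cX$, and call the
lattice they span $\Pi$. By \eqref{e_nonint}, there is a ball $B\subset\Pi\otimes\R$ about $0$
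such that
\begin{equation}\label{e_ball}
\Z\cap I_{F'}(s')\subset\text{interior of }I_{F'}(s_0)\qquad\text{for }s'\in s_0+B,\ \ \cF'<\cF .
\end{equation}
Cut the compact torus $(\Pi\otimes\R)/\Pi$ into $N$ cells, so that any two points of a cell differ
by an element of $\frac12B$. It is important that $N$ is chosen before $p$.

\subsubsection{}\label{s_modp}
Since $\Pi\otimes\Q=H^2(C,\Q)$, no nonzero element of $\Pi$ is numerically trivial on $C$. So there
are $b$ curves in $C$ whose intersection matrix with $\Pi$ is nondegenerate.

Spread all of our data out over a finitely generated ring, and specialize to an algebraically
closed field $k$ of characteristic $p$. By generic freeness, we can preserve the properties of
$\cX$ and $\cZ$ listed above, Lemma~\ref{l_Omega}, the defining properties of $\cK$, the number
$m$, and \eqref{e_dim}. We take $p$ so large that:
\begin{itemize}
\item[---] $p>\max(N,2)$, and $\frac1p\Pi+\frac12B=\Pi\otimes\R$,
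\item[---] $p$ divides neither the degree of $\alpha$ nor the determinant of the intersection matrix.
\end{itemize}
The rest of the paper takes place over $k$, and ends in a contradiction.

\section{Quantization in characteristic $p$}

\subsection{The algebra}

\subsubsection{}\label{s_GE}
Let $\Fr:\cX\to\cX\tw$ be the Frobenius map. Groups act on $\cX\tw$ so that $\Fr$ is equivariant,
which multiplies all weights by $p$. Let $h$ be a coordinate on $\Aa_h$, of the same degree as
$\alpha$ and invariant under $\bA\times\bH$.

The conical action contracts $\cX\tw\times\Aa_h$ onto a projective subset of $\{h=0\}$. We use two
consequences of this, here and for products with $\cF\tw$.

First, every nonempty closed invariant subset meets $h=0$. We refer to this as \emph{contraction}.
Second, Grothendieck's existence theorem holds in its graded form. That is, equivariant coherent
sheaves are the same as compatible systems of such sheaves modulo $h^l$, $l\ge1$. The same is true
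of perfect complexes over an equivariant locally free sheaf of algebras.

\subsubsection{}
Let $W_h$ be the Weyl algebra over $k[[h]]$ on generators $x_i,y_i$, $0\le i\le n$, with
$[y_i,x_j]=h\delta_{ij}$, modulo $x_i^p=y_i^p=0$. Then $W_h[h^{-1}]$ is a matrix algebra of size
$p^{n+1}$, and $W_0=W_h/h$ is a truncated polynomial ring. Let $G$ be the group scheme of
$k[[h]]$-algebra automorphisms of $W_h$, and let $G^l$ be the subgroup that acts trivially modulo $h^l$.

We use the following results of \cite[\S\S3--4]{BK2}, which are reviewed in \cite{BV}.
\begin{itemize}
\item[---] The group $G/G^1$ consists of the automorphisms of $W_0$ that preserve $\sum y_idx_i$
modulo exact forms.
\item[---] The isomorphisms of $\Spec W_0$ with the fibers of $\cZ\to\cZ\tw$ that match
$\sum y_idx_i$ with $\alpha$ modulo exact forms are a $G/G^1$-torsor over $\cZ\tw$ in the flat topology.
\item[---] The map $G/G^2\to G/G^1$ has a canonical section, and $G^l/G^{l+1}\cong W_0/k$ for $l\ge2$.
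\end{itemize}

\begin{Proposition}\label{p_quant}
There is a $\bT\times\bH$-equivariant locally free sheaf of algebras $\cA_\cZ$ on
$\cZ\tw\times\Aa_h$ which equals $\Fr_*\cO_\cZ$ for $h=0$ and is Azumaya for $h\ne0$.
\end{Proposition}

\begin{proof}
Let $\Gm$ act on $W_h$ by scaling the $y_i$ and $h$. Since $\bT\times\bH$ scales $\alpha$, the torsor
above defines a torsor under $(G/G^1)\rtimes\Gm$ on the stack $[\cZ\tw/\bT\times\bH]$. We lift it to
$G/G^2$ by the canonical section.

The obstructions to further lifts lie in $H^2$ of this stack, with coefficients in
$\Fr_*\cO_\cZ/\cO_{\cZ\tw}$ twisted by a character trivial on $\bH$. They vanish, because the
$\bH$-invariants in the cohomology of $\cO_\cZ$ and $\cO_{\cZ\tw}$ are $H^\bullet(\cX,\cO)$ and
$H^\bullet(\cX\tw,\cO)$. The associated bundles with fibers $W_h/h^l$ give a compatible system of
algebras. An $\bH$-equivariant sheaf on $\cZ\tw$ amounts to $p$ sheaves on $\cX\tw$, so this system
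is algebraic by \ref{s_GE}.

The determinant of $\cA_\cZ\otimes\cA_\cZ^{\rm op}\to\End(\cA_\cZ)$ is a power of $h$ times a section
with no zeros on $h=0$, because this is so for $W_h$. By contraction, that section has no zeros at all.
\end{proof}

We define $\cA$ as the $\bH$-invariant pushforward of $\cA_\cZ$ to $\cX\tw\times\Aa_h$. It is a
$\bT$-equivariant locally free algebra, and $\cA/h=\Fr_*\cO_\cX$.

\subsection{The splitting}

\subsubsection{}
A hat will denote base change to the completion, at the vertex, of the ring of $\bA$-invariant
functions. The group $\bA$ still acts algebraically after this base change. Consider the stack
$\fX=[\widehat\cX\tw/\bA]$.

\begin{Lemma}\label{l_Br}
We have $H^1(\fX,\Z/p)=0$, and $H^2(\fX,\Gm)$ has no $p$-torsion. On the core, every line bundle on
$\fX$ is numerically equivalent to $v\tw$ for some $v\in\Pi\otimes\Q$.
\end{Lemma}

\begin{proof}
We have $H^{>0}(\fX,\cO)=0$, and $H^0(\fX,\cO)$ is a complete local ring with residue field $k$. So
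the Artin--Schreier sequence gives the first claim. It also follows that the sheaf
$d\cO=\cO/\cO^p$ has no higher cohomology. Hence $\Omega^1\to\Omega^1/d\cO$ is onto on $H^0$ and
bijective on $H^1$. On the smooth-\'etale site of $\fX$, we have the Cartier sequence
\begin{equation}\label{e_Cartier}
0\to\cO^\times/p\xrightarrow{d\log}\Omega^1\xrightarrow{1-\mathsf C^{-1}}\Omega^1/d\cO\to0 .
\end{equation}

The groups $H^i(\fX,\Omega^1)$ are the $\bA$-invariant hypercohomology of the two-term complex
$\Omega^1\to\cO\otimes(\operatorname{Lie}\bA)^*$ on $\widehat\cX\tw$, see \cite[\S2]{To}. They are
completions of finitely generated graded modules. By Lemma~\ref{l_Omega}, $H^0$ lives in positive
degrees, while $H^1$ lives in degrees $\geq0$ and has dimension at most $b+1$ in degree zero.

The inverse Cartier operator $\mathsf C^{-1}$ multiplies degrees by $p$. By successive
approximation, $1-\mathsf C^{-1}$ is onto on $H^0$. Its kernel on $H^1$ lies in degree zero, where
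it is the fixed space of a $p$-linear operator. So \eqref{e_Cartier} gives
\[
\dim_{\mathbb F_p}H^1(\fX,\cO^\times/p)\le b+1 .
\]
On the other hand, there is an exact sequence
\[
0\to\Pic(\fX)/p\to H^1(\fX,\cO^\times/p)\to H^2(\fX,\Gm)[p]\to0 .
\]
The lattice $\Pi$ and the characters of $\bA$ give $b+1$ independent elements of $\Pic(\fX)/p$. This
is seen from their degrees on the curves of \ref{s_modp} and their weight at one fixed point.
Therefore $H^2(\fX,\Gm)[p]=0$ and $\dim\Pic(\fX)/p=b+1$.

The numerical class on the core and the weight at one fixed point map $\Pic(\fX)$ onto a lattice.
Its rank is at most $b+1$, so our $b+1$ elements span it over $\Q$.
\end{proof}

\subsubsection{}

\begin{Proposition}\label{p_split}
There are $\bA$-equivariant vector bundles $\cV_j$ of rank $p^n$ on $\widehat\cX\tw$ such that
\[
\cA|_{h=1}\cong\prod_{j\in\Z/p}\End(\cV_j).
\]
There are $v_j\in\Pi\otimes\Q$ such that the weights of $\cV_j$ on each fixed component $\cF'$ span
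an interval of length $(p-1)\eta_{F'}$ with center $p\,(v_j)_{F'}+\mathrm{const}_j$.
\end{Proposition}

\begin{proof}
The subgroup $\mu_p\subset\bH$ acts trivially on $\cZ\tw$, and the fibers of $\cA$ are the
$\mu_p$-invariants in the fibers of $\cA_\cZ$. \'Etale locally, $\cA_\cZ|_{h=1}=\End(V)$ and the
action of $\mu_p$ lifts to $V=\bigoplus_{j\in\Z/p}V_j$. The invariants are $\prod\End(V_j)$. The
lifts form a torsor under the character group $\Z/p$ of $\mu_p$. By Lemma~\ref{l_Br}, this torsor is
trivial on $\fX$, so the factors are defined globally.

Let $z\in\cZ\tw$ lie over a point of $\cF'$. Modify the action of $\bA$ by a homomorphism to $\bH$, so
that it fixes the part of $\cZ$ over $\cF'$. This does not affect $\cA$. Now $\bA\times\mu_p$ acts on
the fiber of $\cA_\cZ$ at $(z,h)$, with a character that does not depend on $h$. Computing it at
$h=0$, we get
\[
(1+u+\dots+u^{p-1})\,\Phi(a),\qquad
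\Phi(a)=p^{\dim\cF'}\prod_{w\in N_{F'}}(1+a^{w}+\dots+a^{(p-1)w}),
\]
where $u^p=1$. Computing it at $h=1$, we get $f(a,u)f(a^{-1},u^{-1})$, where $f=\sum f_j(a)u^j$ is the
character of $V$.

Take $|a|=1$, and let $u\neq1$ be a complex $p$th root of unity. We find $|f(a,u)|^2=0$. Hence all
$f_j$ are equal, and
\[
f_j(a)f_j(a^{-1})=\Phi(a)/p .
\]
In particular, each factor is an Azumaya algebra of degree $p^n$. By Lemma~\ref{l_Br} it is
$\End(\cV_j)$, and the character of $\cV_j$ at $\cF'$ is $f_j$ times a monomial.

The last equation shows that the weights of $\cV_j$ span an interval of length $(p-1)\eta_{F'}$. It
also shows that all roots of $f_j$ are roots of unity other than $1$. So $f_j$ is palindromic, and the
center of the interval is the weight of $\det\cV_j$ divided by $p^n$.

By Lemma~\ref{l_Br}, $\det\cV_j$ is numerically equivalent on the core to $p^nv_j\tw$ for some $v_j$.
A numerically trivial equivariant line bundle on the core has the same weight at all fixed points,
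since any two fixed components are joined by a chain of orbit closures. This gives the formula for
the center.
\end{proof}

\section{Proof of Proposition \ref{p_top}}

\subsection{Quantizing the envelope}

\subsubsection{}
Let $s\in s_0+\Pi$, and define $\cK_s$ from $\cK$ by \eqref{e_twist}. Put $Y=\cX\tw\times\cF\tw$, and
pull $\cA$ back to $Y\times\Aa_h$. A module over $\cA/h$ is then a sheaf on $\cX\times\cF\tw$. Consider
\[
\cK^\flat=(1\times\Fr)_*\cK_s .
\]
It satisfies the same weight bounds as $\cK_s$. Let $\cU\subset\cX$ be the complement of the strata
below $\cF$, and let $\Gamma=\Attr(\cF)\tw\subset\cU\tw\times\cF\tw$.

\begin{Proposition}\label{p_E}
There is a $\bT$-equivariant perfect complex $\cE$ of $\cA$-modules on $Y\times\Aa_h$ with
$\cE|_{h=0}=\cK^\flat$, such that:
\begin{itemize}
\item[(a)] over $\cU\tw$, it is a vector bundle of rank $p^{d+1}$ on $\Gamma\times\Aa_h$, which as an
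$\cA$-module does not depend on $s$;
\item[(b)] its weights at each $\cF'$ lie in the interval of length $(2p-1)\eta_{F'}$ that has the same
center as $I_{F'}(s)$.
\end{itemize}
\end{Proposition}

We prove this in three steps.

\subsubsection{}
We first deform $\cO_{\Attr(\cF)}$ over $\cU$. Cover $\Attr(\cF)$ by invariant affine open subsets of
$\cU$ which meet $\cF$ and no other fixed component. On such a chart, the ideal of $\Attr(\cF)$ is
generated by the functions of positive weight. Let $\mathcal M_l$ be the quotient of $\cA/h^l$ by the
left ideal generated by all elements of positive weight.

We claim that $\mathcal M_l$ is flat over $k[h]/h^l$. The group $\Ext^2(\cO_{\Attr},\cO_{\Attr})$ on the
chart consists of sections of $\Lambda^2$ of the normal bundle, so its weights are negative. Hence some
flat $\bA$-equivariant deformation of $\cO_{\Attr}$ exists. It has no positive weights and is generated
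by a vector of weight zero, so it is a quotient of $\mathcal M_l$. The quotient map is an isomorphism
modulo $h$ and its target is flat, so it is an isomorphism.

The same argument on overlaps shows that the modules $\mathcal M_l$ glue, and the result is
$\bT$-equivariant. Central functions of positive weight kill it. It is therefore a sheaf on
$\Attr(\cF)\tw$, which we place on the graph $\Gamma$. This deforms $\cK^\flat$ over $\cU$, modulo every
power of $h$.

\subsubsection{}
The obstruction to lifting a deformation of $\cK^\flat$ from $\cA/h^l$ to $\cA/h^{l+1}$ lies in the
equivariant group $\Ext^2(\cK^\flat,h^l\cK^\flat)$. If it vanishes, the lifts form a torsor under
$\Ext^1$, see \cite{Lo}. Both statements are compatible with restriction to open subsets.

By Lemma~\ref{l_stratum}(a) and \ref{s_loc}, restriction to $\cU\times\cF\tw$ is an isomorphism on these
groups. So the system $\mathcal M_l$ extends, order by order, to a deformation of $\cK^\flat$. By
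\ref{s_GE}, it comes from a complex $\cE$ on $Y\times\Aa_h$.

\subsubsection{}
By contraction, every weight of $\cE$ at $\cF'$ occurs already for $h=0$. There we are restricting
$\cK_s$ to $\Fr^{-1}((\cF')\tw)\times\cF$. The structure sheaf of this thickening of $\cF'$ is filtered by
the truncated symmetric powers of the conormal bundle. Their weights lie between $\pm(p-1)\eta_{F'}$,
which proves (b). It also shows that $\supp\cE$ misses $\cF'$, and hence its stratum, unless $\cF'\le\cF$.

Let $e$ be the graded ring of all, not necessarily invariant, endomorphisms of $\cE$. Then $e/he$ embeds
in the same ring for $\cK^\flat$. The weights of the latter are bounded above, since $\cK^\flat$ is
supported on the attracting set. By the graded Nakayama lemma, so are the weights of $e$. Thus functions
of positive weight act nilpotently on $\cE$, and $\cE$ is supported on the attracting set.

Over $\cU\tw$, the support of $\cE$ therefore lies in $\Attr(\cF)\tw\times\cF\tw\times\Aa_h$. Every nonempty
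closed $\bT$-invariant subset of this space meets $h=0$: flow first by $\bA$, then by the conical action.
The locus where $\cE$ fails to be a vector bundle on $\Gamma\times\Aa_h$ is closed, invariant, and misses
$h=0$. So it is empty. The rank is that of $\Fr_*\cO_{\Attr(\cF)}$, namely $p^{d+1}$.

Finally, in each fixed weight, the cohomology of an equivariant coherent sheaf on $\Gamma\times\Aa_h$ has
degrees bounded below. Hence an equivariant isomorphism given modulo all powers of $h$ is algebraic.
Since $\mathcal M_l$ does not depend on $s$, this proves (a). \qed

\subsection{The envelope reappears}

\subsubsection{}
By Proposition~\ref{p_split}, on $\widehat Y$ we have
\begin{equation}\label{e_dec}
\cE|_{h=1}=\bigoplus_{j\in\Z/p}\cV_j\otimes E_j ,
\end{equation}
where the $E_j$ are $\bA$-equivariant complexes of coherent sheaves. Over $\cU\tw$, the complex $E_j$ is a
vector bundle on $\widehat\Gamma$. Its rank $r_j$ does not depend on $s$, and $\sum_jp^nr_j=p^{d+1}$.

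Sort the indices $j$ with $r_j>0$ by the cell of \ref{s_N} that contains $v_j$. One of the $N$ cells gives
a set $J$ with
\begin{equation}\label{e_J}
\sum_{j\in J}p^nr_j\ \ge\ p^{d+1}/N\ >\ p^d .
\end{equation}
By \ref{s_modp}, we can now choose $s\in s_0+\Pi$ so that $s/p-v_j\in s_0+\frac12B$ for one $j\in J$.
Twisting $\cV_j$ by $M\tw$, $M\in\Pi$, adds $M$ to $v_j$. After such twists,
\begin{equation}\label{e_sj}
s_j:=s/p-v_j\in s_0+B\qquad\text{for all }j\in J .
\end{equation}

\subsubsection{}

\begin{Lemma}\label{l_again}
For $j\in J$, after a twist by a character of $\bA$, the complex $E_j$ has a direct summand
$\cK\tw\otimes\cG_j$, where $\cG_j$ is pulled back from a vector bundle of rank $r_j$ on $\widehat\cF\tw$.
\end{Lemma}

\begin{proof}
Compare Proposition~\ref{p_E}(b) with Proposition~\ref{p_split}. The weights of $E_j$ at $\cF'$ lie in an
interval of length
\[
(2p-1)\eta_{F'}-(p-1)\eta_{F'}=p\,\eta_{F'},
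\]
with center $s_{F'}-p(v_j)_{F'}$ plus a constant. This interval is $p\,I_{F'}(s_j)+\kappa$, for some
$\kappa$ that does not depend on $F'$.

For $F'=F$, the interval is $[\kappa,\kappa+p\eta_F]$. Near $\cF$, the complex $E_j$ is a nonzero vector
bundle on $\widehat\Gamma$. Let $\cG_j$ be the restriction of this bundle to the fixed locus. The exterior
algebra of the conormal bundle of $\Gamma$ contains the weights $0$ and $p\eta_F$. So $\kappa$ is the only
weight of $\cG_j$, and we twist to make $\kappa=0$. The bundle is then generated by its sections of weight
zero, and is isomorphic to $\pi^*\cG_j$.

The subgroup $\mu_p\subset\bA$ acts trivially on $Y$. Let $E'_j$ be the summand of $E_j$ on which it acts
trivially. Away from the lower strata, $E'_j$ agrees with $\cK\tw\otimes\cG_j$. At $\cF'<\cF$, its weights
are multiples of $p$ in $p\,I_{F'}(s_j)$. By \eqref{e_ball} and \eqref{e_sj}, they lie in the interior of
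$p\,I_{F'}(s_0)$, as do the weights of $\cK\tw$. Normal weights on $Y$ are also multiplied by $p$. So
Lemma~\ref{l_stratum}(a), in the form \ref{s_loc}, gives $E'_j\cong\cK\tw\otimes\cG_j$.
\end{proof}

\subsection{Counting}

\subsubsection{}
Recall that $m>0$ is the top cohomological degree of $\cK$, and hence of $\cK_s$. By contraction, it is
the top degree of $\cE$. So the sheaf $\cH=\cH^m(\cE)$ restricts to $\cH^m$ of each fiber
$h=\mathrm{const}$.

Let $\zeta\in Y$ be a generic point of the support of $\cH^m(\cK\tw)$, and let $\ell>0$ be the length of
this sheaf at $\zeta$. The closure $\bar\zeta$ is $\bT$-invariant, and $\dim\bar\zeta\le d$ by
\eqref{e_dim}. Since $\cK_s$ and $\cK$ differ by a line bundle,
\begin{equation}\label{e_up}
\len_\zeta\cH|_{h=0}=\len_\zeta\Fr_*\cH^m(\cK_s)=p^{\dim\bar\zeta}\,\ell\ \le\ p^d\ell .
\end{equation}

\subsubsection{}
The stalk of $\cH$ at $(\zeta,0)$ has finite length modulo $h$, so its dimension is at most one. Its
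length modulo $h$ is therefore at least its length at the generic point of $\bar\zeta\times\Aa_h$. By
conical equivariance, the latter can be computed on the fiber $h=1$. Thus
\begin{equation}\label{e_semi}
\len_\zeta\cH|_{h=1}\ \le\ \len_\zeta\cH|_{h=0}.
\end{equation}

\subsubsection{}
Since $\bar\zeta$ meets the fiber over the vertex, the flat map $\widehat Y\to Y$ has $\zeta$ in its
image. Lengths at $\zeta$ may thus be compared on $\widehat Y$. From \eqref{e_dec},
Lemma~\ref{l_again} and \eqref{e_J}, we get
\[
\len_\zeta\cH|_{h=1}\ \ge\ \sum_{j\in J}p^nr_j\,\ell\ >\ p^d\ell .
\]
This contradicts \eqref{e_up} and \eqref{e_semi}. Proposition~\ref{p_top} is proved, and with it
Theorem~\ref{t_CM}. \qed

\end{document}
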